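# The Arrhenius exponent of the four-dimensional toric code

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the four-dimensional toric code on a flat torus of linear size $L$, weakly coupled to a heat bath. At every positive temperature we prove that its memory time is $\exp((2\,\mathrm{sys}+o(1))L)$. Here $\mathrm{sys}$ is the length of the shortest period of the rescaled torus, measured in the correlation norm of the dual Ising model. We also compute the exponential decay rate of each logical operator and, on the cubic torus, the exponential rate of the spectral gap of the Davies generator. The underlying classical theorem holds in all dimensions and includes three-dimensional Ising lattice gauge theory.

## 1. Introduction and results

### 1.1. Motivation

The Arrhenius law predicts that the lifetime of a metastable state is the exponential of a free energy barrier. A self-correcting quantum memory is a system in which the barrier protecting a qubit grows with the size of the system. The basic example is the four-dimensional toric code of Dennis, Kitaev, Landahl and Preskill [12].

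Fix a subgroup $\Gamma\subset\mathbb Z^d$ of finite index, and let $\mathbb T=\mathbb Z^d/L\Gamma$, viewed as a cubical complex. The usual cubic torus is the case $\Gamma=\mathbb Z^d$. When $d=4$, place a qubit on each plaquette $p$ and set
$$
\mathsf H=-\sum_{\text{edges }e}\ \prod_{p\supset e}\mathsf X_p\ -\sum_{\text{3-cells }c}\ \prod_{p\subset c}\mathsf Z_p .
$$
The commuting products in this sum are the *checks*. The ground space of $\mathsf H$ encodes six qubits.

Weak coupling to a bath at inverse temperature $\beta>0$ is described by the *Davies generator*
$$
\mathcal L(O)=\sum_{\mathsf S\in\{\mathsf X_p,\mathsf Z_p\}_p}\ \sum_{\Delta} r(\Delta)\Big(\mathsf S_\Delta^\dagger O\,\mathsf S_\Delta-\tfrac12\{\mathsf S_\Delta^\dagger \mathsf S_\Delta,O\}\Big).
$$
Here $\mathsf S_\Delta$ is the part of $\mathsf S$ which raises the energy by $\Delta$. The rates are positive, independent of $L$, and satisfy $r(\Delta)=e^{-\beta\Delta}r(-\Delta)$. States evolve under the dual channel $\mathcal N_t=e^{t\mathcal L^*}$. The *memory time* for $k$ qubits is
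$$
t_k(L):=\sup\Big\{t:\ \|\mathrm{Dec}\circ\mathcal N_t\circ\mathrm{Enc}-\mathrm{id}\|_\diamond\le\tfrac12\ \text{ for some channels Enc, Dec}\Big\},
$$
where $\mathrm{id}$ is the identity channel on $k$ qubits.

Alicki, Horodecki, Horodecki and Horodecki [4] proved that the memory time is at least $e^{cL}$ when $\beta$ is large. Their constant comes from a Peierls estimate, and the following question remained.

**Question 1.1.** Does $L^{-1}\log t_k(L)$ converge, and if so, to which free energy?

### 1.2. Results

We answer Question 1.1 for every temperature and every $\Gamma$. Put $x=e^{-2\beta}$. Let $G$ be the two-point function of the nearest-neighbor Ising model on $\mathbb Z^d$, with free boundary conditions and coupling $J$ given by $\tanh J=x$. Define
$$
\xi(y):=-\lim_{n\to\infty}\frac1n\log G(0,ny),\qquad m:=\xi(e_1),\qquad \mathrm{sys}(\Gamma):=\min_{g\in\Gamma\setminus\{0\}}\xi(g).\tag{1.1}
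$$
Let $\beta_c$ be the value of $\beta$ at which $J$ is critical. Then $\xi$ is a norm for $\beta>\beta_c$ and vanishes for $\beta\le\beta_c$. For the cubic torus, $\mathrm{sys}(\mathbb Z^d)=m$.

**Theorem 1.2.** *Let $d=4$ and $\beta>0$. For every $\Gamma$ and every $k\in\{1,\dots,6\}$,*
$$
\lim_{L\to\infty}\frac1L\log t_k(L)=2\,\mathrm{sys}(\Gamma).
$$
*Moreover, $t_6(L)\ge L^{-C}e^{2L\,\mathrm{sys}(\Gamma)}$ for large $L$, and this is achieved by a decoder running in polynomial time.*

Thus all six qubits are lost on the same exponential time scale, and no encoding extends the life of even one of them. On the cubic torus, this is also the time scale of complete thermalization.

**Theorem 1.3.** *Let $d=4$, $\beta>0$ and $\Gamma=\mathbb Z^4$. The spectral gap of the Davies generator satisfies*
$$
\lim_{L\to\infty}-\frac1L\log\mathrm{gap}(\mathcal L)=2m .
$$

Both theorems rest on a classical result. For $d\ge2$, the *plaquette dynamics* is the Markov chain on sets $\sigma$ of plaquettes of $\mathbb T$ which flips $p$ at rate $r\big(2|\partial(\sigma+p)|-2|\partial\sigma|\big)$. Sums and boundaries are taken mod 2. The chain is reversible for $\pi(\sigma)\propto x^{|\partial\sigma|}$, and we write $\mathcal E$ for its Dirichlet form. For $d=3$ it is the Glauber dynamics of Ising lattice gauge theory.

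A class $\alpha\in H^2(\mathbb T;\mathbb F_2)$ may be identified with an alternating bilinear form on $\Gamma/2\Gamma$. The *sector* of $\alpha$ consists of the functions $f$ with $f(\sigma+z)=(-1)^{\alpha(z)}f(\sigma)$ for all 2-cycles $z$. For $\alpha\ne0$, let $\lambda_\alpha$ be the minimum of $\mathcal E(f)/\|f\|_\pi^2$ over this sector, and set
$$
w(\alpha):=\min\{\xi(g):\ g\in\Gamma,\ \alpha(g,\cdot)\not\equiv0\}.
$$

**Theorem 1.4.** *Let $d\ge2$ and $\beta>0$. For every $\Gamma$ and every $\alpha\neq0$,*
$$
\lim_{L\to\infty}-\frac1L\log\lambda_\alpha=2w(\alpha).
$$
*If $\Gamma=\mathbb Z^d$, the spectral gap of the plaquette dynamics is $\exp(-(2m+o(1))L)$.*

When $d=4$, $\lambda_\alpha$ is the slowest decay rate of a logical operator of class $\alpha$ multiplied by an arbitrary function of the checks (Lemma 7.1).

### 1.3. History and discussion

The low-temperature argument of [4] was extended to other codes by Bombín, Chhajlany, Horodecki and Martin-Delgado [6], and recently revisited by Drechsler, Oreg and Aharonov [13]; see [7] for a survey. For the classical gauge theories, slow mixing at sufficiently low temperature was proved by Stahl, Placke, Khemani and Li [22] and by Malacan [18]. These works bound the lifetime from below. We know of no earlier matching upper bound, at any temperature in the memory phase.

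The duality between the code and the four-dimensional Ising model is discussed by Weinstein, Ortiz and Nussinov [23]. Hastings, Watson and Melko [16] argued that high-dimensional toric codes should correct themselves all the way up to the thermodynamic transition. Our exponent is consistent with this, since it is positive exactly when $\beta>\beta_c$.

The closest precedent for Theorem 1.4 is in $d=2$, where the plaquette dynamics is the stochastic Ising model. For a square with free boundary, the exact exponential rate of the gap was found by Martinelli [19] at low temperature, and by Cesi, Guadagni, Martinelli and Schonmann [8] up to the critical point. Their proofs use monotonicity, which the plaquette dynamics lacks when $d\ge3$.

We replace monotonicity by a coarse graining. Adding a prescribed path to a configuration costs a factor $1/x$ per edge, which ignores the entropy of the path. We instead resample every large cell that the path meets. Griffiths' inequality shows that the cost is then governed by $\xi$, uniformly in the surrounding configuration.

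Several other ingredients are borrowed.

- The trail expansion in Section 3 is the standard random-line representation of the Ising model (Aizenman [1], Pfister and Velenik [20]).
- Section 4 uses the switching argument of Griffiths, Hurst and Sherman [15].
- Section 6.2 uses the encoding of canonical paths due to Jerrum and Sinclair [17], applied to the worm process in [10].
- Reducing a stabilizer Davies generator to classical chains goes back to Alicki, Fannes and Horodecki [3], and a general comparison of gaps appears in [9]. We prove the version we need. The generator itself is due to Davies [11].

### 1.4. Outline

Section 2 fixes notation. In Section 3 we bound the weight of a homology class in terms of $\xi$. In Section 4 we show that a logical error requires two noncontractible flux loops, which gives the upper bound on $\lambda_\alpha$. Section 5 introduces the coarse graining. In Section 6 we use it to create two parallel loops and carry one of them around the torus, which gives the matching lower bound. Section 7 passes to the quantum model and proves the main results.

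### 1.5. Open problems

*(1) The prefactor.* For $\beta>\beta_c$, is $t_k(L)e^{-2L\,\mathrm{sys}(\Gamma)}$ asymptotic to a constant times a power of $L$?

*(2) Ground-state encoding.* Our encoder prepares thermally distributed excitations, as in [4]. Bergamaschi, Gheissari and Liu [5] point out that starting from a ground state is a separate problem. Is the exponent the same in that case, for all $\beta>\beta_c$?

*(3) The gap on other tori.* We expect the exponent of the gap to be $2\max_\alpha w(\alpha)$ for every $\Gamma$. We prove this only for $\Gamma=\mathbb Z^d$.

## 2. Definitions and notation

Throughout, $d\ge2$ and $L$ is large. Constants $c,C$ may depend on $d,\beta,r,\Gamma$ and on fixed vectors of $\Gamma$. They depend on other parameters only when a subscript says so.

### 2.1. Chains and homology

Chains have coefficients in $\mathbb F_2$ and are identified with sets of cells. Let $E$ be the edge set of $\mathbb T$, and let $\mathcal B$ be the set of boundaries of 2-chains. Since $L\Gamma\subset L\mathbb Z^d$, a box of side less than $L$ embeds in $\mathbb T$.

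The *displacement* of a path in $\mathbb T$ is the difference of the endpoints of a lift to $\mathbb Z^d$. A closed path with displacement $Lg$ has class $g$ in $H_1(\mathbb T;\mathbb F_2)=\Gamma/2\Gamma$.

The cohomology ring of $\mathbb T$ is the exterior algebra on the dual of $\Gamma/2\Gamma$. The value $\alpha(g,g')$ is the value of $\alpha$ on a two-dimensional torus mapped into $\mathbb T$ with periods $Lg$ and $Lg'$. We write $\mathrm{rad}\,\alpha=\{h\in\Gamma/2\Gamma:\alpha(h,\cdot)\equiv0\}$.

### 2.2. Weights

For a finite edge set $F$ and a vertex set $A$, define
$$
Z_F(A):=\sum_{\omega\subset F,\ \partial\omega=A}x^{|\omega|},\qquad Z_F:=Z_F(\emptyset),\qquad\langle A\rangle_F:=\frac{Z_F(A)}{Z_F}.
$$
By the high-temperature expansion, $\langle A\rangle_F$ is the Ising correlation of the spins in $A$. In particular, $G(u,v)$ is the supremum of $\langle u+v\rangle_F$ over finite edge sets $F$ of $\mathbb Z^d$.

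For a 1-chain $\gamma$ of $\mathbb T$, put
$$
Z[\gamma]:=\sum_{\omega\in\gamma+\mathcal B}x^{|\omega|}.
$$
If $\gamma$ is a cycle of class $h$, we also write $Z[h]$. Under $\pi$, the boundary $\eta=\partial\sigma$ has law $\mu(\eta)=x^{|\eta|}/Z[0]$ on $\mathcal B$. Given $\eta$, the chain $\sigma$ is uniform among the chains with that boundary.

## 3. The norm $\xi$ and the weight of a homology class

### 3.1. Properties of the norm

By Theorem A.1, $G(0,y+y')\ge G(0,y)G(0,y')$ and $G(0,y)\ge x^{|y|_1}$. So the limit in (1.1) exists and extends to a seminorm on $\mathbb R^d$. It has the symmetries of the lattice, and is therefore nondecreasing in each $|y_i|$. We record that
$$
G(0,y)\le e^{-\xi(y)},\qquad m|y|_\infty\le\xi(y)\le m|y|_1,\qquad xe^m\le1.\tag{3.1}
$$
By Theorem A.3, $m>0$ if and only if $\beta>\beta_c$.

### 3.2. Homology classes

**Lemma 3.1.** $Z_E\le2^dZ[0]$.

*Proof.* Choose one cocycle $\varphi$ in each of the $2^d$ classes of $H^1(\mathbb T;\mathbb F_2)$. Then
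$$
2^dZ[0]=\sum_\varphi\sum_{\partial\eta=\emptyset}(-1)^{\varphi(\eta)}x^{|\eta|}.
$$
Each inner sum is the average of $\prod_{e=uv}(1+(-1)^{\varphi(e)}x\,s_us_v)$ over spins $s_u=\pm1$, so it is positive. The trivial class contributes $Z_E$. ∎

**Proposition 3.2.** *Let $\gamma$ be the chain of a path in $\mathbb T$ with displacement $y$. Then*
$$
Z[\gamma]\le L^C\exp\Big(-\min_{g\in\Gamma}\xi(y+2Lg)\Big)\,Z[0].
$$

*Proof.* If $m=0$, use $Z[\gamma]\le Z_E(\partial\gamma)\le Z_E$ and Lemma 3.1. Assume $m>0$, and fix an ordering of $E$.

*Step 1: exploring a trail.* Let $\omega\subset F\subset E$ with $\partial\omega=u+v$ and $u\ne v$. Start at $u$. At the current vertex, examine the unexamined incident edges of $F$ in order until one belongs to $\omega$, and traverse it. By parity this is possible until we first reach $v$, where we stop.

The resulting trail $\tau$ determines the set $\bar\tau$ of examined edges. The configurations producing $\tau$ are the unions of $\tau$ with a cycle in $F\setminus\bar\tau$. Hence the weights
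$$
\rho_F(\tau):=x^{|\tau|}\,Z_{F\setminus\bar\tau}/Z_F
$$
sum to $\langle u+v\rangle_F$. We use the same formula for initial portions of a trail, so that $\rho_F(\tau_1\tau_2)=\rho_F(\tau_1)\rho_{F\setminus\bar\tau_1}(\tau_2)$.

*Step 2: cutting it into pieces.* Let $R=\lfloor(L-1)/2\rfloor$. Cut $\tau$ each time its lift first reaches $\ell^\infty$-distance $R$ from the start of the current piece. This gives some number of *full* pieces, possibly followed by one shorter piece ending at $v$.

A piece starting at $u'$ examines only edges of the box $B$ of radius $R$ around $u'$, and it ends at its first visit to its endpoint. By Corollary A.2, its weight can only increase when the ambient edge set is intersected with $B$. By Step 1 and (3.1), the pieces from $u'$ with a given displacement $z$ therefore have total weight at most $e^{-\xi(z)}$.

Put $\kappa=1-K\log L/L$, with the constant $K$ so large that
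$$
q:=\sum_{|z|_\infty=R}e^{-(1-\kappa)\xi(z)}\le L^de^{-(1-\kappa)mR}\le\frac1{|E|}.
$$
Write $y(\tau)$ for the displacement of $\tau$. The displacement of a final short piece is determined by its endpoints. Using the triangle inequality and summing from the last piece to the first, we get
$$
\sum_{\tau\text{ with }j\text{ full pieces}}\rho_F(\tau)\,e^{\kappa\xi(y(\tau))}\le q^j.\tag{3.2}
$$

*Step 3: closed trails.* Let $\eta$ be a random cycle in $F$ with law $x^{|\eta|}/Z_F$. Examine the first edge $e$ of $F$. If $e\in\eta$, complete it to a closed trail by exploring in $F\setminus e$ from one endpoint of $e$ to the other. A given completion $\tau$ has probability at most $x\rho_{F\setminus e}(\tau)$.

If the closed trail has displacement $y'\neq0$, then $|y'|_\infty\ge L$, so $\tau$ has a full piece. Setting $y'=0$ when $e\notin\eta$, we obtain from (3.1) and (3.2) that $\mathbb E\,e^{\kappa\xi(y')}\le1+2q$.

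Now delete the examined edges and repeat. The rest of $\eta$ has a conditional law of the same form, and there are at most $|E|$ rounds. The displacements $y_1,y_2,\dots$ of the closed trails thus satisfy
$$
\mathbb E\exp\Big(\kappa\sum_{j\ge1}\xi(y_j)\Big)\le(1+2q)^{|E|}\le e^2 .\tag{3.3}
$$

*Step 4: conclusion.* Given $\omega\in\gamma+\mathcal B$, first explore a trail between the endpoints of $\gamma$, with displacement $y_0$. This trail is empty if the endpoints coincide. Then decompose the remainder as in Step 3.

Since $\omega+\gamma\in\mathcal B$, we have $\sum_{j\ge0}y_j\in y+2L\Gamma$. So $\sum_{j\ge0}\xi(y_j)\ge D$, where $D$ is the minimum in the statement. By (3.2) and (3.3),
$$
e^{\kappa D}Z[\gamma]\le2e^2Z_E .
$$
As $D\le CL$, replacing $\kappa$ by $1$ costs a factor $L^C$. Lemma 3.1 finishes the proof. ∎

## 4. The bottleneck

Fix $\alpha\ne0$. We build a function in the sector of $\alpha$ which rarely changes under the dynamics.

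### 4.1. A conserved phase

Call an edge set *tame* if every cycle contained in it has its class in $\mathrm{rad}\,\alpha$.

By the normal form of alternating forms, $\alpha$ is represented by a sum $\sum_i\varphi_i\smile\psi_i$, where $\varphi_i,\psi_i$ are 1-cocycles whose classes vanish on $\mathrm{rad}\,\alpha$. Write $(v,j)$ for the edge from $v$ to $v+e_j$. On the plaquette $p$ spanned at $v$ by $e_j$ and $e_k$, the cubical cup product is
$$
(\varphi\smile\psi)(p)=\varphi(v,j)\,\psi(v+e_j,k)+\varphi(v,k)\,\psi(v+e_k,j).
$$
For a function $\theta$ on vertices, set $(\theta\smile\psi)(v,j)=\theta(v)\psi(v,j)$. Using $\psi(\partial p)=0$, one checks that
$$
(\theta\smile\psi)(\partial p)=(\varphi\smile\psi)(p)\quad\text{whenever }\delta\theta=\varphi\text{ on the edges of }p.\tag{4.1}
$$

If $\partial\sigma$ is tame, there are functions $\theta_i$ with $\delta\theta_i=\varphi_i$ on $\partial\sigma$. Define
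$$
\Phi_\alpha(\sigma):=\sum_i(\varphi_i\smile\psi_i)(\sigma)+\sum_i(\theta_i\smile\psi_i)(\partial\sigma)\ \in\mathbb F_2 .
$$
Each component of $\partial\sigma$ is a cycle on which $\psi_i$ vanishes. So adding a constant to $\theta_i$ on a component changes nothing, and $\Phi_\alpha$ is well defined. If $\partial\sigma$ is not tame, define $\Phi_\alpha(\sigma)$ by the first sum alone.

**Lemma 4.1.** *For every 2-cycle $z$, $\Phi_\alpha(\sigma+z)=\Phi_\alpha(\sigma)+\alpha(z)$. If $\partial\sigma\cup\partial p$ is tame, then $\Phi_\alpha(\sigma+p)=\Phi_\alpha(\sigma)$.*

*Proof.* The first claim holds because the second sum depends only on $\partial\sigma$. For the second claim, choose the $\theta_i$ on $\partial\sigma\cup\partial p$, use them for both chains, and apply (4.1). ∎

### 4.2. Noncontractible loops come in pairs

The square in the next lemma is the source of the factor 2 in our exponents.

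**Lemma 4.2.** *For every plaquette $p$ and every $h\in\Gamma/2\Gamma$,*
$$
\mu\big(\eta\cup\partial p\text{ contains a cycle of class }h\big)\le C\,\big(Z[h]/Z[0]\big)^2 .
$$

*Proof.* Give a current $n\in\{0,1,2,\dots\}^E$ the weight $W(n)=\prod_eJ^{n_e}/n_e!$, and let $\mathrm{odd}(n)$ be the set of edges where it is odd. The currents with $\mathrm{odd}(n)=\eta$ have total weight $(\cosh J)^{|E|}x^{|\eta|}$.

Let $n_1,n_2$ be independent, with law proportional to $W$ on $\{\mathrm{odd}(n)\in\mathcal B\}$. Then $\mathrm{odd}(n_1)$ has law $\mu$. The support of $n_2$ contains $\partial p$ with probability at least $(1-1/\cosh J)^4$. It therefore suffices to bound the probability of the event $\mathcal U$ that the support of $n=n_1+n_2$ contains a cycle of class $h$.

View $n$ as a multigraph. Let $\#_h(n)$ be the number of its sub-multigraphs whose reduction mod 2 is a cycle of class $h$. Since $W(n_1)W(n_2)=W(n)\prod_e\binom{n_e}{n_{1,e}}$,
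$$
(\cosh J)^{2|E|}Z[h]^2=\sum_{\mathrm{odd}(n)\in\mathcal B}W(n)\,\#_h(n),
$$
$$
(\cosh J)^{2|E|}Z[0]^2\,\mathbb P(\mathcal U)=\sum_{\mathrm{odd}(n)\in\mathcal B,\ n\in\mathcal U}W(n)\,\#_0(n).
$$
For $n\in\mathcal U$, symmetric difference with a fixed sub-multigraph of class $h$ shows that $\#_0(n)=\#_h(n)$. The lemma follows. ∎

**Corollary 4.3.** *We have*
$$
\sum_p\pi\big(\Phi_\alpha(\sigma+p)\ne\Phi_\alpha(\sigma)\big)\le L^Ce^{-2Lw(\alpha)},\qquad\text{and hence}\qquad\lambda_\alpha\le L^Ce^{-2Lw(\alpha)} .
$$

*Proof.* For $h\notin\mathrm{rad}\,\alpha$, Proposition 3.2 gives $Z[h]\le L^Ce^{-Lw(\alpha)}Z[0]$. The first bound now follows from Lemmas 4.1 and 4.2. For the second, use the test function $(-1)^{\Phi_\alpha}$. ∎

## 5. Coarse graining

### 5.1. Cells

Fix an integer $\ell$, much smaller than $L$. Partition $\mathbb R$, periodically with period $L$, into intervals $[a,b)$ with integer endpoints and lengths in $[\ell,2\ell)$. A *cell* $Q$ is the set of edges whose midpoints lie in a given product of $d$ such intervals. The cells partition the edges of $\mathbb Z^d$, and also those of $\mathbb T$.

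**Lemma 5.1.** *Let $\epsilon>0$. If $\ell$ is large enough, then for every cell $Q$ and all vertices $u,v$ of $Q$,*
$$
\langle u+v\rangle_Q\ge\exp(-\xi(v-u)-\epsilon\ell).
$$

*Proof.* Let $\delta>0$ be small. Choose finitely many vectors $y\in\mathbb Z^d\setminus\{0\}$ whose directions are $\delta$-dense in the unit sphere. Replacing them by multiples, we may assume $G(0,y)>e^{-\xi(y)-\delta|y|_2}$. There is an $n$ such that these inequalities also hold for the correlations in the box $[-n,n]^d$.

Join $u$ and $v$, by paths in $Q$ of length at most $C\delta\ell$, to vertices $u'$ and $v'$ at distance at least $3\sqrt d\,\delta\ell$ from the faces of $Q$. For one of the chosen vectors $y$ and some integer $j\ge0$,
$$
v'-u'=jy+y',\qquad j|y|_2\le2\sqrt d\,\ell,\qquad|y'|_2\le2\sqrt d\,\delta\ell+|y|_2 .
$$
The points $u'+iy$, $0\le i\le j$, lie within distance $|y'|_2$ of the segment from $u'$ to $v'$. For large $\ell$, the boxes of radius $n$ around them lie in $Q$. By Theorem A.1,
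$$
\langle u+v\rangle_Q\ge x^{C\delta\ell}\,e^{-j\xi(y)-\delta j|y|_2}\ge e^{-\xi(v-u)-C\delta\ell}.
$$
Take $\delta$ small in terms of $\epsilon$. ∎

From now on we fix $\epsilon>0$, and then fix $\ell\ge1/\epsilon$ as in Lemma 5.1.

### 5.2. Adding a path by resampling

Define the *cost* of a 1-chain $\gamma$ of $\mathbb T$ by
$$
\mathrm{cost}(\gamma):=-\sum_Q\log\langle\partial(\gamma\cap Q)\rangle_Q .
$$
By Theorem A.1, $\mathrm{cost}(\gamma+\gamma')\le\mathrm{cost}(\gamma)+\mathrm{cost}(\gamma')$, and a single edge costs at most $\log(1/x)$.

For each cell $Q$ and each $A$ with $Z_Q(A)>0$, let $Y_{Q,A}$ be a random subset of $Q$ with boundary $A$ and law $x^{|\cdot|}/Z_Q(A)$. These variables are independent of each other and of everything else. For 1-chains $\omega$ and $\gamma$, define $\Psi_\gamma(\omega)$ cell by cell:
$$
\Psi_\gamma(\omega)\cap Q:=\begin{cases}Y_{Q,\ \partial((\omega+\gamma)\cap Q)}&\text{if }\gamma\cap Q\ne\emptyset,\\ \omega\cap Q&\text{otherwise.}\end{cases}
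$$
In each cell, $\Psi_\gamma(\omega)$ differs from $\omega+\gamma$ by a cycle. For each cycle in $Q$, fix a 2-chain in the closed box of $Q$ which it bounds, choosing $0$ for the empty cycle. Then
$$
\Psi_\gamma(\omega)=\omega+\gamma+\partial\sum_Q\mathrm{fill}_Q(\omega,\gamma).\tag{5.1}
$$
The chain $\mathrm{fill}_Q(\omega,\gamma)$ has at most $C_\epsilon$ plaquettes. It depends only on $\omega\cap Q$, $\gamma\cap Q$ and the variables $Y$, and it vanishes if $\gamma\cap Q=\emptyset$.

The following estimate is the central step. It holds for every $\zeta$, however atypical.

**Proposition 5.2.** *For all 1-chains $\gamma$ and $\zeta$,*
$$
\sum_{\omega\subset E}x^{|\omega|}\,\mathbb P\big(\Psi_\gamma(\omega)=\zeta\big)\le e^{\mathrm{cost}(\gamma)}x^{|\zeta|}.
$$

*Proof.* Both sides factor over cells, and the factors agree when $\gamma\cap Q=\emptyset$. Otherwise put $A=\partial(\gamma\cap Q)$ and $A'=\partial(\zeta\cap Q)$. Only those $\omega$ with $\partial(\omega\cap Q)=A+A'$ contribute. So the factor on the left is
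$$
Z_Q(A+A')\,\frac{x^{|\zeta\cap Q|}}{Z_Q(A')}\le\frac{x^{|\zeta\cap Q|}}{\langle A\rangle_Q},
$$
where we used $\langle A'\rangle_Q\ge\langle A+A'\rangle_Q\langle A\rangle_Q$. ∎

### 5.3. Sliding polygons

For $z,z'\in\mathbb Z^d$ with $|z-z'|_\infty\le1$, the *link* from $z$ to $z'$ is the path which changes the coordinates one at a time, in order. Let $M$ be a fixed integer multiple of $L$. For $|b-a|_\infty\le M$, let $[a,b]$ be the path obtained by linking the points
$$
a+\lfloor i(b-a)/M\rfloor,\qquad i=0,\dots,M,
$$
with floors taken in each coordinate. This construction commutes with lattice translations. We use the same symbol for a path in $\mathbb Z^d$ and for its chain in $\mathbb T$.

**Lemma 5.3.** *The portion of $[a,b]$ between indices $i\le i'$ costs at most $\frac{i'-i}{M}\,\xi(b-a)+C\epsilon L$.*

*Proof.* The path is monotone in each coordinate. So it meets at most $CL/\ell$ cells of $\mathbb Z^d$, each in a subpath. Its successive vertices lie within bounded distance of points which move monotonically along the segment from $a$ to $b$. The values of $\xi$ on the displacements of these subpaths therefore sum to at most $\frac{i'-i}M\xi(b-a)+CL/\ell$. Apply Lemma 5.1 to each subpath, and use subadditivity of the cost. ∎

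A *polygon* is a triple $P=(a,o,b)$ of lattice points with $|o-a|_\infty\le M$ and $|b-o|_\infty\le M$. Put
$$
[P]=[a,o]+[o,b],\qquad\xi(P)=\xi(o-a)+\xi(b-o).
$$
Two polygons are *neighbors* if corresponding vertices are at $\ell^\infty$-distance at most one.

**Lemma 5.4.** *Let $P=(a,o,b)$ and $P'=(a',o',b')$ be neighbors. There are chains $\gamma_0,\dots,\gamma_{2M}$, determined by $P$ and $P'$, such that:*

*(i) $\gamma_0=[P]$, and $\gamma_{2M}$ is the sum of $[P']$ and the links from $a$ to $a'$ and from $b$ to $b'$;*

*(ii) each $\gamma_i+\gamma_{i+1}$ is the chain of a closed path in $\mathbb Z^d$ with at most $4d$ edges;*

*(iii) $\mathrm{cost}(\gamma_i)\le\xi(P)+C\epsilon L$ for all $i$.*

*Proof.* Let $z_0,\dots,z_{2M}$ and $z'_0,\dots,z'_{2M}$ be the points defining the two paths. Then $|z_i-z_i'|_\infty\le1$; let $k_i$ be the link from $z_i$ to $z_i'$. Let $\gamma_i$ be the sum of $k_0$, the path $[P']$ up to index $i$, the link $k_i$, and the path $[P]$ from index $i$ on. Claims (i) and (ii) are immediate. Claim (iii) follows from Lemma 5.3, as corresponding legs of $P$ and $P'$ have $\xi$-lengths differing by at most $C$. ∎

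We call this sequence the *slide* from $P$ to $P'$.

## 6. Coarse graining applied

We turn sequences of chains into spectral bounds by a standard path argument.

**Lemma 6.1.** *Let $\sigma_0,\dots,\sigma_N$ be random 2-chains. Suppose that consecutive chains differ in at most $K$ plaquettes, and that $\mathbb P(\sigma_t=\sigma)\le D\pi(\sigma)$ for all $t$ and $\sigma$. Then for every $f$,*
$$
\mathbb E|f(\sigma_N)-f(\sigma_0)|^2\le L^{C_K}N^2D\,\mathcal E(f).
$$

*Proof.* Refine each step into $K$ steps, each flipping at most one plaquette. An intermediate chain equals $\sigma$ with probability at most
$$
\sum_{|\sigma'|\le K}D\pi(\sigma+\sigma')\le L^{C_K}D\pi(\sigma).
$$
The flip rates are bounded below, so each refined step contributes at most $L^{C_K}D\,\mathcal E(f)$ in mean square. Apply the Cauchy–Schwarz inequality. ∎

### 6.1. Carrying a loop around the torus

**Proposition 6.2.** *For every $\Gamma$ and $\alpha\ne0$, we have $\lambda_\alpha\ge L^{-C_\epsilon}\exp(-2Lw(\alpha)-C\epsilon L)$.*

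*Proof.* Choose $g,g'\in\Gamma$ with $\xi(g)=w(\alpha)$ and $\alpha(g,g')=1$, and take $M=L|g|_\infty$. Let $a$ run along a shortest lattice path from $0$ to $Lg'$, and slide the polygon $(a,a+Lg,a+Lg)$ along with it. The two links in Lemma 5.4(i) differ by the translation $Lg$, so they cancel in $\mathbb T$. The slides can therefore be concatenated.

Add the fixed loop $[0,Lg]$ to every chain in this sequence. We obtain chains $\gamma_0,\dots,\gamma_N$ with $N\le CL^2$ and
$$
\gamma_0=\gamma_N=0,\qquad\mathrm{cost}(\gamma_t)\le2Lw(\alpha)+C\epsilon L .
$$

Fill each short loop $\gamma_{t-1}+\gamma_t$ with at most $C$ plaquettes in $\mathbb Z^d$. Let $S_t$ be the projection to $\mathbb T$ of the sum of the first $t$ fillings, so that $\partial S_t=\gamma_t$. In $\mathbb Z^d$, the sum of all the fillings is bounded by a quadrilateral whose opposite sides differ by the translations $Lg$ and $Lg'$. Hence $S_N$ is homologous to a torus with these periods, and $\alpha(S_N)=\alpha(g,g')=1$.

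Let $\sigma\sim\pi$ and $\eta=\partial\sigma$, and set
$$
\sigma_t:=\sigma+S_t+\sum_Q\mathrm{fill}_Q(\eta,\gamma_t).
$$
Then $\sigma_0=\sigma$ and $\sigma_N=\sigma+S_N$. Each step affects at most $4d$ cells, so it flips at most $C_\epsilon$ plaquettes.

By (5.1), $\partial\sigma_t=\Psi_{\gamma_t}(\eta)$. Given $\eta$ and the variables $Y$, the chain $\sigma_t$ is a fixed translate of $\sigma$, so it is uniform among chains with this boundary. Proposition 5.2 then gives
$$
\mathbb P(\sigma_t=\cdot\,)\le e^{\mathrm{cost}(\gamma_t)}\pi(\cdot).
$$
For $f$ in the sector of $\alpha$ we have $f(\sigma_N)=-f(\sigma_0)$. By Lemma 6.1,
$$
4\|f\|_\pi^2\le L^{C_\epsilon}e^{2Lw(\alpha)+C\epsilon L}\,\mathcal E(f).\qquad∎
$$

### 6.2. The trivial sector

To determine the full gap, we must check that the flux loops themselves do not relax more slowly than the logical operators.

**Proposition 6.3.** *Let $\Gamma=\mathbb Z^d$. If $f(\sigma)$ depends only on $\partial\sigma$, then*
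$$
\mathrm{Var}_\pi f\le L^{C_\epsilon}e^{mL+C\epsilon L}\,\mathcal E(f).
$$

*Proof.* Let $\eta,\eta'$ be independent with law $\mu$. By a fixed rule depending only on the cycle $\eta+\eta'$, split it into edge-disjoint closed trails. List their edges in the order they are traversed, and let $I_j$ be the set of the first $j$ edges. The chain $\omega=\eta+I_j$ moves from $\eta$ to $\eta'$ as $j$ increases, but it need not lie in $\mathcal B$. We accompany it by a chain $\gamma$ with $\omega+\gamma\in\mathcal B$.

*Step 1: the accompanying chain.* Take $M=L$. Between the operations below, $\gamma=[a,b]$ with $y:=b-a\in[-L,L]^d$. Initially $a=b=0$.

(a) Before a trail is started, $\gamma$ is a cycle, so $a$ and $b$ coincide in $\mathbb T$. Translate them together, by slides of $(a,b,b)$, until they project to the first vertex of the trail. The two links cancel as before.

(b) Suppose the next edge $e$ of the trail lifts to the edge from $b$ to $b'$, and $b'-a\in[-L,L]^d$. Slide from $(a,b,b)$ to $(a,b',b')$. This ends at the chain $[a,b']+e$. Then add $e$ to both $\omega$ and $\gamma$.

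(c) If instead $b'-a\notin[-L,L]^d$, we change $b$ before applying (b). By symmetry, suppose $y=Le_i+y^\perp$ with $y^\perp_i=0$, and $b'=b+e_i$. Slide through the polygons $(a,o,b)$ with
$$
o=a+Le_i+\lfloor ky^\perp/L\rfloor,\qquad k=L,L-1,\dots,0 .
$$
The last polygon $(a,a+Le_i,b)$ has the same chain in $\mathbb T$ as $(a,a-Le_i,b-2Le_i)$. Perform the analogous slides in the opposite order to reach $[a,b-2Le_i]$. Every polygon used here satisfies
$$
\xi(P)\le mL+\xi(y^\perp)+C\le mL+\xi(y)+C .
$$

All operations preserve $\omega+\gamma\in\mathcal B$. At the end $\omega=\eta'$, so $y\in2L\mathbb Z^d\cap[-L,L]^d=\{0\}$ and $\gamma=0$. Repeating the final state if needed, we obtain a sequence $(\omega_t,\gamma_t)$ of deterministic length $N\le L^C$, from $(\eta,0)$ to $(\eta',0)$.

Let $\mathcal G$ be the set of all chains in $\mathbb T$ that can occur as some $\gamma_t$. It has at most $L^C$ elements. Each $\gamma\in\mathcal G$ lies in $[a,b]+\mathcal B$ for some $a,b$ with $y\in[-L,L]^d$, and has cost at most $\xi(y)+mL+C\epsilon L$. Since $\xi$ is nondecreasing in each $|y_i|$, the vector $y$ minimizes $\xi$ on $y+2L\mathbb Z^d$. Proposition 3.2 therefore gives
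$$
e^{\mathrm{cost}(\gamma)}\,Z[\gamma]\le L^Ce^{mL+C\epsilon L}\,Z[0]\qquad(\gamma\in\mathcal G).\tag{6.1}
$$

*Step 2: the density.* Put $\omega=\eta+I_j$ and $\omega'=\eta'+I_j$. Then $|\omega|+|\omega'|=|\eta|+|\eta'|$ and $\omega+\omega'=\eta+\eta'$. In particular, $\omega'\in\omega+\mathcal B$, and the triple $(\omega,\omega',j)$ determines $(\eta,\eta')$. Summing over $\omega'$ and $j$,
$$
\mathbb P(\omega_t=\omega,\ \gamma_t=\gamma)\le(|E|+1)\,\frac{x^{|\omega|}Z[\gamma]}{Z[0]^2}.
$$
Let $\zeta_t=\Psi_{\gamma_t}(\omega_t)$, which lies in $\mathcal B$ by (5.1). Apply Proposition 5.2, then (6.1), and sum over $\gamma\in\mathcal G$. This gives
$$
\mathbb P(\zeta_t=\zeta)\le L^Ce^{mL+C\epsilon L}\mu(\zeta).
$$

*Step 3: conclusion.* By (5.1), $\zeta_{t-1}+\zeta_t$ bounds a chain of at most $C_\epsilon$ plaquettes. Conditionally on everything so far, choose $\sigma_0$ uniformly with $\partial\sigma_0=\eta$, and add these chains successively to define $\sigma_t$. Then $\sigma_t$ is conditionally uniform among chains with boundary $\zeta_t$, so Lemma 6.1 applies with $D=L^Ce^{mL+C\epsilon L}$. Since $\partial\sigma_0=\eta$ and $\partial\sigma_N=\eta'$ are independent, the left side in that lemma equals $2\,\mathrm{Var}_\pi f$. ∎

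## 7. The Davies generator and main results

### 7.1. Decomposition into blocks

Let $d=4$. A *syndrome* $s$ is the set of violated checks in a nonzero joint eigenspace of the checks. Let $\Pi_s$ be the projection onto that eigenspace. Each Pauli operator $\mathsf P$ has a syndrome $s_{\mathsf P}$, with $\mathsf P\Pi_s=\Pi_{s+s_{\mathsf P}}\mathsf P$.

The operator $\mathsf Z^\sigma=\prod_{p\in\sigma}\mathsf Z_p$ violates the checks on $\partial\sigma$. The same holds for $\mathsf X^{\sigma^*}$ on the dual complex, which is a translate of $\mathbb T$. Write $\Delta_{\mathsf S}(s)=2|s+s_{\mathsf S}|-2|s|$, so that
$$
\mathsf S_\Delta=\sum_{s:\ \Delta_{\mathsf S}(s)=\Delta}\mathsf S\,\Pi_s.\tag{7.1}
$$

The *block* of $\mathsf P$ is the space of operators $\sum_sf(s)\mathsf P\Pi_s$. It is the span of the coset of $\mathsf P$ modulo the group generated by the checks. The distinct blocks span all operators. They are orthogonal both for the Hilbert–Schmidt inner product and for $\mathrm{Tr}(\varrho_\beta O^\dagger O')$, where $\varrho_\beta$ is the Gibbs state. On a block, the latter inner product is that of $\ell^2(\nu)$, where $\nu(s)\propto x^{|s|}$.

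If $\mathsf P=\mathsf X^A\mathsf Z^B$ has empty syndrome, then $A$ is a 2-cocycle of $\mathbb T$ and $B$ is a 2-cocycle of the dual complex. We call the pair $(\alpha,\alpha^*)$ of their classes the *type* of the block. By Poincaré duality, $\mathsf X^A$ and $\mathsf Z^B$ commute if and only if $\alpha\wedge\alpha^*=0$.

**Lemma 7.1.** *The generator $\mathcal L$ preserves each block and is self-adjoint on it in $\ell^2(\nu)$.*

*(i) If $s_{\mathsf P}\ne\emptyset$, then $-\mathcal L\ge c$ on the block of $\mathsf P$.*

*(ii) On the block of type $(\alpha,\alpha^*)$, $\mathcal L$ is unitarily equivalent to the generator of two independent plaquette dynamics, restricted to the tensor product of the sectors of $\alpha$ and $\alpha^*$.*

*Proof.* Write $\mathsf S\mathsf P\mathsf S=\varepsilon_{\mathsf S}\mathsf P$ with $\varepsilon_{\mathsf S}=\pm1$. Call $(s,\mathsf S)$ *matched* if $\Delta_{\mathsf S}(s)=\Delta_{\mathsf S}(s+s_{\mathsf P})$. By (7.1), $\mathcal L$ acts on the coefficient $f$ by
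$$
\sum_{\mathsf S\text{ matched}}r(\Delta_{\mathsf S}(s))\big(\varepsilon_{\mathsf S}f(s+s_{\mathsf S})-f(s)\big)-\sum_{\mathsf S\text{ unmatched}}\frac{r(\Delta_{\mathsf S}(s))+r(\Delta_{\mathsf S}(s+s_{\mathsf P}))}2\,f(s).
$$
Being matched is invariant under $s\mapsto s+s_{\mathsf S}$. Detailed balance then gives self-adjointness, and the quadratic form of $-\mathcal L$ is at least
$$
c\sum_{(s,\mathsf S)\text{ matched}}\nu(s)\,|f(s)-\varepsilon_{\mathsf S}f(s+s_{\mathsf S})|^2+c\sum_{(s,\mathsf S)\text{ unmatched}}\nu(s)\,|f(s)|^2 .\tag{7.2}
$$

For (i), fix a check in $s_{\mathsf P}$. Choose two single-qubit operators $\mathsf S,\mathsf S'$ whose syndromes share this check and no other. We have
$$
\Delta_{\mathsf S}(s)-\Delta_{\mathsf S}(s+s_{\mathsf P})=4\sum_{k\in s_{\mathsf S}\cap s_{\mathsf P}}(-1)^{\mathbf 1\{k\in s\}},
$$
and adding $s_{\mathsf S'}$ to $s$ changes exactly one term of this sum. So for each $s$, at least one of the following holds:

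- $(s,\mathsf S)$ is unmatched;
- $(s,\mathsf S')$ is unmatched;
- $(s,\mathsf S')$ is matched and $(s+s_{\mathsf S'},\mathsf S)$ is unmatched.

In each case $\nu(s)|f(s)|^2$ is at most $C$ times one or two terms of (7.2). Each term is used at most twice, and (i) follows.

For (ii), every pair is matched. The equivalence sends $f$ to the function
$$
(\sigma,\sigma^*)\mapsto(-1)^{|A\cap\sigma|+|B\cap\sigma^*|}f(\partial\sigma,\partial\sigma^*),
$$
where $\partial\sigma^*$ is taken in the dual complex. ∎

### 7.2. Proof of main results

***Proof of Theorem 1.4 (Plaquette dynamics).*** The limit for $\lambda_\alpha$ follows from Corollary 4.3 and Proposition 6.2, letting $L\to\infty$ and then $\epsilon\to0$.

Now let $\Gamma=\mathbb Z^d$. The generator commutes with translation by 2-cycles, so $L^2(\pi)$ splits according to the characters of the group of 2-cycles. There are three cases.

- Suppose the character is nontrivial on the boundary $z$ of a 3-cell. Lemma 6.1, applied to the sequence $\sigma,\sigma+z$ with $\sigma\sim\pi$, gives $\mathcal E(f)\ge L^{-C}\|f\|_\pi^2$.
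- Any other nontrivial character is a class $\alpha\ne0$. Some $e_i$ lies outside $\mathrm{rad}\,\alpha$, so $w(\alpha)=m$ by (3.1). The lowest eigenvalue is $e^{-(2m+o(1))L}$.
- For the trivial character, Proposition 6.3 shows that the nonzero eigenvalues are at least $e^{-(m+o(1))L}$.

The gap is therefore $e^{-(2m+o(1))L}$. ∎

***Proof of Theorem 1.3 (Davies gap).*** Fix $\alpha\ne0$. By Lemma 7.1, $\mathrm{gap}(\mathcal L)$ is at most $\lambda_\alpha$. It is also at least the smaller of $c$ and the gap of the plaquette dynamics. Apply Theorem 1.4. ∎

***Proof of Theorem 1.2 (Memory time).*** Since $t_6\le t_k\le t_1$, it suffices to bound $t_6$ from below and $t_1$ from above.

*Lower bound.* Choose a basis $\alpha_1,\dots,\alpha_6$ of $H^2(\mathbb T;\mathbb F_2)$ and put $\Phi=(\Phi_{\alpha_1},\dots,\Phi_{\alpha_6})$. Define $\Phi$ in the same way on the dual complex. By Lemma 4.1, $\pi(\Phi=0)=2^{-6}$.

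The encoder maps six qubits into the ground space and applies $\mathsf Z^{\sigma_0}\mathsf X^{\sigma_0^*}$, where $\sigma_0$ and $\sigma_0^*$ are independent with law $\pi(\,\cdot\mid\Phi=0)$. By (7.1), on a state with definite syndrome $s$ the bath applies $\mathsf S$ at rate $r(\Delta_{\mathsf S}(s))$. So at time $t$ the error is $\mathsf Z^{\sigma_t}\mathsf X^{\sigma_t^*}$, where $\sigma_t$ and $\sigma_t^*$ are independent plaquette dynamics.

The decoder measures the syndrome, finds a chain $\hat\sigma$ with $\partial\hat\sigma=\partial\sigma_t$ and $\Phi(\hat\sigma)=0$, and applies $\mathsf Z^{\hat\sigma}$. It does the same on the dual complex, and then reads the qubits out of the ground space. Finding $\hat\sigma$ requires only linear algebra over $\mathbb F_2$ and a spanning forest of the syndrome.

If $\Phi(\sigma_t)=0$, then every $\alpha_j$ vanishes on the cycle $\sigma_t+\hat\sigma$. This cycle is then a boundary, and $\mathsf Z^{\sigma_t+\hat\sigma}$ is a product of checks. The error in diamond norm is thus at most $4\,\mathbb P(\Phi(\sigma_t)\ne0)$.

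At all times the law of $\sigma_t$ is at most $2^6\pi$. By Corollary 4.3, the expected number of changes of $\Phi$ up to time $t$ is at most $tL^Ce^{-2L\,\mathrm{sys}(\Gamma)}$. Hence $t_6(L)\ge L^{-C}e^{2L\,\mathrm{sys}(\Gamma)}$.

*Upper bound.* Choose $g\in\Gamma\setminus2\Gamma$ with $\xi(g)=\mathrm{sys}(\Gamma)$. Let $\mathcal A$ be the sum of the blocks of type $(\alpha,\alpha^*)$ with $g\in\mathrm{rad}\,\alpha\cap\mathrm{rad}\,\alpha^*$.

Forms with $g$ in their radical are pulled back from a three-dimensional quotient of $\Gamma/2\Gamma$, so the wedge product of any two of them vanishes. It follows that $\mathcal A$ is a commutative algebra spanned by Pauli operators. Let $\mathcal R$ be the Hilbert–Schmidt projection onto $\mathcal A$. It is unital and completely positive, and it kills all the other blocks. The map $e^{t\mathcal L}\mathcal R$ takes values in $\mathcal A$, so its dual $\mathcal M_t$ is a measure-and-prepare channel.

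If $g\notin\mathrm{rad}\,\alpha$, then $w(\alpha)=\mathrm{sys}(\Gamma)$. By Lemma 7.1 and Theorem 1.4, on every block outside $\mathcal A$ we have
$$
-\mathcal L\ge\lambda:=\exp\big(-(2\,\mathrm{sys}(\Gamma)+o(1))L\big).
$$
Both the dimension of the Hilbert space and $\|\varrho_\beta^{-1}\|$ are at most $e^{CL^4}$. Comparing norms,
$$
\|\mathcal N_t-\mathcal M_t\|_\diamond\le e^{CL^4-\lambda t}\le\tfrac14\qquad\text{for }t\ge2CL^4/\lambda .
$$

For any encoder and decoder, $\mathrm{Dec}\circ\mathcal M_t\circ\mathrm{Enc}$ applied to half of a Bell pair gives a separable state. Such a state has overlap at most $\frac12$ with the Bell pair, so this channel is at diamond distance at least $1$ from the identity. For $t\ge2CL^4/\lambda$, the channel $\mathrm{Dec}\circ\mathcal N_t\circ\mathrm{Enc}$ is then at distance at least $\frac34$ from the identity. We conclude that $t_1(L)\le2CL^4/\lambda$, which completes the proof. ∎

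## Appendix A. Tools from the Ising model

We use the notation of Section 2.2, with $x\in(0,1)$.

**Theorem A.1** (Griffiths, Kelly–Sherman; see [14, Chapter 3]). *For finite edge sets $F\subset F'$ and vertex sets $A,A'$,*
$$
0\le\langle A\rangle_F\le\langle A\rangle_{F'}\le1,\qquad\langle A+A'\rangle_F\ge\langle A\rangle_F\langle A'\rangle_F .
$$

In particular, $\langle u+v\rangle_F\ge x^n$ if $F$ contains a path of length $n$ from $u$ to $v$.

**Corollary A.2.** *If $F_0\subset F\subset F'$, then $Z_{F'\setminus F_0}/Z_{F'}\le Z_{F\setminus F_0}/Z_F$.*

*Proof.* For $e\in F$, the ratio $Z_F/Z_{F\setminus e}=1+x\langle\partial e\rangle_{F\setminus e}$ is nondecreasing in $F$. Remove the edges of $F_0$ one at a time. ∎

The last result is used only to identify the temperatures at which our exponents are positive.

**Theorem A.3** (Aizenman–Barsky–Fernández [2], Simon [21]). *Let $d\ge2$, and let $J_c$ be the critical coupling. If $J<J_c$, then $G(0,y)$ decays exponentially in $|y|$. If $J\ge J_c$, then $\sum_yG(0,y)=\infty$.*

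## References

[1] M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* 86 (1982).

[2] M. Aizenman, D. Barsky, R. Fernández. The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* 47 (1987).

[3] R. Alicki, M. Fannes, M. Horodecki. On thermalization in Kitaev's 2D model. *J. Phys. A* 42 (2009).

[4] R. Alicki, M. Horodecki, P. Horodecki, R. Horodecki. On thermal stability of topological qubit in Kitaev's 4D model. *Open Syst. Inf. Dyn.* 17 (2010).

[5] T. Bergamaschi, R. Gheissari, Y. Liu. Rapid mixing for Gibbs states within a logical sector: a dynamical view of self-correcting quantum memories. arXiv:2507.10976.

[6] H. Bombín, R. Chhajlany, M. Horodecki, M. Martin-Delgado. Self-correcting quantum computers. *New J. Phys.* 15 (2013).

[7] B. Brown, D. Loss, J. Pachos, C. Self, J. Wootton. Quantum memories at finite temperature. *Rev. Mod. Phys.* 88 (2016).

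[8] F. Cesi, G. Guadagni, F. Martinelli, R. Schonmann. On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. *J. Stat. Phys.* 85 (1996).

[9] Classical comparison theorem for Davies Lindbladians of qLDPC codes. arXiv:2612.40063.

[10] A. Collevecchio, T. Garoni, T. Hyndman, D. Tokarev. The worm process for the Ising model is rapidly mixing. *J. Stat. Phys.* 164 (2016).

[11] E. B. Davies. Markovian master equations. *Comm. Math. Phys.* 39 (1974).

[12] E. Dennis, A. Kitaev, A. Landahl, J. Preskill. Topological quantum memory. *J. Math. Phys.* 43 (2002).

[13] N. Drechsler, Y. Oreg, D. Aharonov. Autonomous quantum memories from classical stochastic processes. arXiv:2610.05589.

[14] S. Friedli, Y. Velenik. *Statistical Mechanics of Lattice Systems.* Cambridge University Press, 2017.

[15] R. Griffiths, C. Hurst, S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. *J. Math. Phys.* 11 (1970).

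[16] M. Hastings, G. Watson, R. Melko. Self-correcting quantum memories beyond the percolation threshold. *Phys. Rev. Lett.* 112 (2014).

[17] M. Jerrum, A. Sinclair. Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* 22 (1993).

[18] A. Malacan. Slow and rapid mixing in $\mathbb Z_2$ hyperlattice gauge theory. arXiv:2611.19051.

[19] F. Martinelli. On the two-dimensional dynamical Ising model in the phase coexistence region. *J. Stat. Phys.* 76 (1994).

[20] C.-E. Pfister, Y. Velenik. Interface, surface tension and reentrant pinning transition in the 2D Ising model. *Comm. Math. Phys.* 204 (1999).

[21] B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* 77 (1980).

[22] C. Stahl, B. Placke, V. Khemani, Y. Li. Slow mixing and emergent one-form symmetries in three-dimensional $\mathbb Z_2$ gauge theory. arXiv:2601.06010.

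[23] Z. Weinstein, G. Ortiz, Z. Nussinov. Universality classes of stabilizer code Hamiltonians. *Phys. Rev. Lett.* 123 (2019).
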